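\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\newtheorem{theorem}{\bf Theorem}[subsection]
\newtheorem{prop}[theorem]{\bf Proposition}
\newtheorem{cor}[theorem]{\bf Corollary}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{definition}[theorem]{\bf Definition}
\numberwithin{equation}{subsection}

\def\A{\mathbb A}\def\C{\mathbb C}\def\F{\mathbb F}\def\N{\mathbb N}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cS{\mathcal S}\def\cO{\mathcal O}\def\cC{\mathcal C}\def\cE{\mathcal E}
\def\go{\mathfrak o}\def\ep{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\parindent=0pt
\parskip=5pt
\title[The fundamental theorem over $p$-adic fields]{The fundamental theorem for regular prehomogeneous vector spaces over $p$-adic fields}
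\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} {\it We prove the local functional equation for the zeta distributions of every regular prehomogeneous vector space over a $p$-adic field. The group need not be reductive, partial Fourier transforms are allowed, and nothing is assumed about the singular set or the residue characteristic. When the group is split reductive and has one open orbit over every $p$-adic field, we show that the gamma factor is, up to a constant, a product of Tate factors. The same data give the Igusa zeta function for large $p$, and the $b$-function. No classification is used.}

AMS classification: 11S90, 11S40, 22E35

{\small\tableofcontents}

\section*{Introduction}

The aim of this paper is to establish the ``fundamental theorem'' of the theory of prehomogeneous vector spaces over a $p$-adic field $F$, with regularity as the only hypothesis.

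Let $G$ be a connected linear algebraic group acting on a vector space $V$ with a dense orbit $\Omega$. Let $f$ be the family of basic relative invariants and let $\Omega_1,\dots,\Omega_\nu$ be the $G(F)$-orbits in $\Omega(F)$. A multiplicative character $\omega$ defines the zeta distributions
$$Z_i(\omega,\Phi)=\int_{\Omega_i}\Phi(x)\,\omega(f(x))\,dx .$$
The fundamental theorem asserts that, if $V$ is regular, the Fourier transform carries their span to the span of the corresponding distributions on $V^*$. Equivariance gives this only modulo distributions supported on the singular set. Over $\R$ these are removed by a differential operator. Over $F$ no such operator is available, and they have been excluded one orbit at a time, under assumptions on the singular orbits and their stabilizers.

Theorem \ref{main} removes these assumptions. In section \ref{s1} we reduce it to the following statement, in which $G_0$ is the common kernel of the characters of $G$: if the integrals of $\Phi$ over all generic $G_0(F)$-orbits vanish, then so do those of its Fourier transform.

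We deduce this local statement from the Poisson formula over a number field. Two obstacles appear. First, a global sum may fail to distinguish the local orbits. Lemma \ref{isol} constructs a number field over which it does distinguish them. Second, over that field the generic stabilizers may have rational characters, and then the mean value of a theta series diverges. In section \ref{s2} we show that the leading term of the divergence is still a positive combination of orbital integrals. The proof is completed in section \ref{s3}.

Section \ref{s4} treats the split reductive spaces having one open orbit over every $p$-adic field. The split spaces of Type I in \cite{HR1} are examples. Theorem \ref{explicit} attaches to such a space finitely many positive integers $a_j$ and cocharacters $\lambda_j$ such that
$$\gamma(\omega)=\ep_F\prod_j\gamma(a_j,\omega\circ\lambda_j,\psi),\qquad
\int_{V(\go)}|f(x)|^s\,dx=\prod_j\frac{1-q^{-a_j}}{1-q^{-a_j-\langle\lambda_j,s\rangle}} .$$
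The first formula holds for every $F$ and the second for large $p$. The second comes from counting bundles with a section on an elliptic curve. The constant $\ep_F$ is $1$ for large $p$. We do not determine it for the remaining primes, nor do we evaluate the gamma matrix when there are several open orbits.

Our starting point is the work of Harinck and Rubenthaler on spaces of commutative parabolic type. Their functional equation for the minimal spherical series \cite{HR2} rests on the orbit analysis of \cite{HR1} and on a verification of the hypothesis of F.~Sato's theorem \cite{Sa2}. That theorem extends those of Igusa \cite{I1} and Kimura \cite{Ki1}. The functional equation of Li \cite{Li1} also carries a hypothesis on the boundary, and the conditional state of the $p$-adic theory is recorded in \cite[\S1.2]{Li2}. For the archimedean theorem see \cite{SS,Sa1}, and for its analogues over finite fields and finite rings of large residue characteristic see \cite{DG,CHe}. We also recall references to an unpublished manuscript of Gyoja on the reductive $p$-adic case, which we have not seen. The spaces of section \ref{s4} are called universally transitive \cite{KKH}. Product formulas for them were obtained case by case, for irreducible, simple and many $2$-simple spaces, in \cite{I2,Ho,Wak}.

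Several ideas are borrowed. The use of the Poisson formula, with an oscillating function at an auxiliary place, to study a local Fourier transform is due to Waldspurger \cite{Wal}. Kazhdan and Polishchuk \cite{KP} applied it to stable distributions on certain representations with connected reductive generic stabilizer. The estimate by Tamagawa numbers in section \ref{count} follows the approach of H.~Saito \cite{Sai}, who assumed that the singular set is a hypersurface. The archimedean test function in section \ref{gamma} is that of Sato and Shintani \cite{SS}.

\section{Zeta distributions}\label{s1}

\subsection{Regular prehomogeneous vector spaces}\hfill

Let $G$ be a connected linear algebraic group over a field of characteristic $0$. Let $V=E\oplus U$ be a sum of two $G$-modules and put $V'=E\oplus U^*$. We make two hypotheses.

\begin{itemize}
\item[$(\bf H_1)$] {\it $G$ has a Zariski dense orbit $\Omega$ in $V$.}
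\item[$(\bf H_2)$] {\it There is a relative invariant $Q$ such that the map $\varphi_Q(x)=(x_E,d_U\log Q(x))$ from $\Omega$ to $V'$ is dominant.}
\end{itemize}

For $E=0$ this is the usual notion of regularity. In general $U$ is a regular subspace in the sense of F.~Sato. The following facts are standard (\cite[\S\S1--2]{Sa1}, \cite[Chap.~2]{Ki2}).

(a) $V'$ satisfies the same hypotheses, with dense orbit $\Omega'$ and invariant $Q'$. The maps $\varphi_Q:\Omega\to\Omega'$ and $\varphi_{Q'}:\Omega'\to\Omega$ are equivariant isomorphisms.

(b) Let $f_1,\dots,f_r$ be equations of the geometric components of codimension one of $V\setminus\Omega$. Every relative invariant is a monomial in them, up to a scalar. Their characters form a basis of the group of characters of $G$ which are trivial on a generic stabilizer $G_x$. This group contains $\det_U^2$.

Let $T$ be the torus with this character group and $\chi:G\to T$ the projection. We choose the $f_i$ so that the Galois group permutes them. Then $T$ is the unit group of an \'etale algebra $A$, and $f=(f_i)$ is a polynomial map $V\to A$ with $f(gx)=\chi(g)f(x)$. By (a), the space $V'$ gives the same torus, and a map $f':\Omega'\to T$ with $f'(gy)=\chi(g)f'(y)$.

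Put $P=f_1\cdots f_r$, $V_P=\{P\ne0\}$ and $G_0=[G,G]R_u(G)$. Since $T=G/G_0G_x$, the geometric fibres of $f$ in $\Omega$ are the $G_0$-orbits. By equivariance $f:V_P\to T$ is smooth, and $V_P\setminus\Omega$ has codimension at least $2$ in each fibre. The fibres of $V_P\to T$ are closed in $V$. They carry the $G_0$-invariant volume form $\theta$, the quotient of $dx$ by an invariant form on $T$.

\subsection{The functional equation}\hfill

Let the ground field be a finite extension $F$ of $\Q_p$, with ring of integers $\go$ and residue field $\F_q$. The case $p=2$ is allowed. Fix a nontrivial additive character $\psi$, and let $\cS(V)$ be the space of locally constant compactly supported functions on $V(F)$. The Fourier transform $\cS(V)\to\cS(V')$ is
$$\widehat\Phi(x_E,\eta)=\int_{U(F)}\Phi(x_E,x_U)\,\psi(\langle x_U,\eta\rangle)\,dx_U .$$
Let $\Omega_1,\dots,\Omega_\nu$ and $\Omega'_1,\dots,\Omega'_\nu$ be the open $G(F)$-orbits. For a character $\omega:T(F)\to\C^*$ put
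$$Z_i(\omega,\Phi)=\int_{\Omega_i}\Phi(x)\,\omega(f(x))\,dx,\qquad
Z'_j(\omega,\Psi)=\int_{\Omega'_j}\Psi(y)\,\omega(f'(y))\,dy .$$
Let $T^1$ be the maximal compact subgroup of $T(F)$ and $\Lambda=T(F)/T^1$. Every character is a product $\omega\xi$, where $\omega$ has finite order and $\xi$ is a character of $\Lambda$. Each integral converges for $\xi$ in a nonempty open set. As the orbits are semi-algebraic, it extends to a rational function of $\xi$ by Denef's theorem \cite{D1}. Let $\delta$ be the positive character of $T(F)$ with $\delta\circ\chi=|\det_U|$.

\begin{theorem}\label{main}
Assume $(\bf H_1)$ and $(\bf H_2)$. There is an invertible matrix $(\gamma_{ji}(\omega))$ of rational functions such that, for all $\Phi\in\cS(V)$ and $1\le j\le\nu$,
$$Z'_j(\omega\delta,\widehat\Phi)=\sum_{i=1}^\nu\gamma_{ji}(\omega)\,Z_i(\omega,\Phi).$$
\end{theorem}

We let $G(F)$ act by $(g\Phi)(x)=|\det_Vg|^{-1}\Phi(g^{-1}x)$. A change of variables gives
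\begin{equation}\label{equiv}
Z_i(\omega,g\Phi)=\omega(\chi(g))Z_i(\omega,\Phi),\qquad
Z'_j(\omega\delta,\widehat{g\Phi})=\omega(\chi(g))Z'_j(\omega\delta,\widehat\Phi).
\end{equation}

\subsection{First reduction}\hfill

Consider the following property, for $\omega$ of finite order and $\Phi\in\cS(V)$.

\begin{itemize}
\item[$(\bf N)$] {\it If $Z_i(\omega\xi,\Phi)=0$ for all $i$ and $\xi$, then $Z'_j(\omega\xi,\widehat\Phi)=0$ for all $j$ and $\xi$.}
\end{itemize}

\begin{lemma}\label{red1}
If $(\bf N)$ holds for all $\omega$ and $\Phi$, then Theorem \ref{main} holds.
\end{lemma}

\begin{proof}
Fix $\omega$ and regard $Z_i(\Phi)=Z_i(\omega\xi,\Phi)$ as an element of the fraction field $\C(\Lambda)$ of $\C[\Lambda]$. The image $\Lambda_0$ of $G(F)$ has finite index in $\Lambda$. Let $\Phi_i$ be the characteristic function of a small ball around $x_i\in\Omega_i$. Then $Z_l(\Phi_i)=0$ for $l\ne i$, and $Z_i(\Phi_i)$ is a nonzero multiple of $\xi(f(x_i))$.

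The quotient $Z_i(\Phi)/Z_i(\Phi_i)$ is invariant under the characters of $\Lambda/\Lambda_0$. It can therefore be written $D_i/D$ with $D,D_i\in\C[\Lambda_0]$ and $D\ne0$. The homomorphism $\C[G(F)]\to\C[\Lambda_0]$ given by $g\mapsto(\omega\xi)(\chi(g))$ is onto; choose lifts $\widetilde D,\widetilde D_i$. By \eqref{equiv}, all the $Z_l$ vanish on $\widetilde D\Phi-\sum_i\widetilde D_i\Phi_i$. Since $\delta$ is a character of $\Lambda$, property $(\bf N)$ and \eqref{equiv} give the functional equation with
$$\gamma_{ji}(\omega\xi)=Z'_j(\omega\xi\delta,\widehat\Phi_i)/Z_i(\omega\xi,\Phi_i).$$
The matrix is invertible because the $Z'_j$ are linearly independent over $\C(\Lambda)$.
\end{proof}

\subsection{Reduction to number fields}\hfill

A group which is not reductive need not descend to a number field, so we use a specialization argument. Let $F_0$ be the algebraic closure of $\Q$ in $F$. We need the following consequence of quantifier elimination and of the theorem on $p$-adic integrals with parameters (\cite{D1}; see \cite{CHa} for the uniform version, which controls the parameters).

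{\it Let $X_{b,m}\subset F^n$, for $b\in F^{n_1}$ and $m\in\Z^{n_2}$, be a family of bounded sets, definable in the valued field $F$ with parameters in $F_0$. There are an integer $N\geq 1$ and finitely many polynomials $h$ over $F_0$ such that $\vol(X_{b,m})$ depends only on $m$ and on the multiplicative classes of the $h(b)$ modulo $1+p^N\go$.}

\begin{lemma}\label{red2}
It suffices to prove $(\bf N)$ for spaces defined over a number field which is dense in $F$.
\end{lemma}

\begin{proof}
Fix $\omega$, $\Phi$ and bases of $E$ and $U$. By Krasner's lemma, $T$ and the two \'etale algebras descend to $F_0$. The group, its action and the invariants are defined over a finitely generated $F_0$-subalgebra of $F$, with spectrum $\mathcal B$. After shrinking $\mathcal B$, it is smooth and each fibre $(G_b,V)$ satisfies $(\bf H_1)$ and $(\bf H_2)$, with basic invariants $f_b$ and $f'_b$. The given space is the fibre at a point $b_0\in\mathcal B(F)$ at which no nonzero element of $F_0[\mathcal B]$ vanishes.

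It follows that the volumes of a definable family are constant for $b$ in a neighbourhood of $b_0$ in $\mathcal B(F)$, and that this neighbourhood does not depend on $m$. In particular, a definable condition which holds at $b_0$ holds near $b_0$.

Choose representatives $x_i\in V(F_0)$ and $y_j\in V'(F_0)$ of the open orbits. They remain systems of representatives for $b$ near $b_0$. Let $N$ be the order of $\omega$. The coefficient of $m\in\Lambda$ in $Z_{i,b}(\omega\xi,\Phi)$ is a fixed finite linear combination of the volumes of the sets
$$\{x\in D\cap G_b(F)x_i\ :\ f_b(x)\in t\,T(F)^N,\ f_b(x)T^1=m\},$$
where $D$ is a ball and $t\in T(F_0)$. Hence $Z_{i,b}(\omega\xi,\Phi)$ is independent of $b$ near $b_0$. The same holds for $Z'_{j,b}(\omega\xi,\widehat\Phi)$. Finally, \'etale coordinates show that $\mathcal B(F_0)$ is dense in $\mathcal B(F)$. A fibre over $F_0$ is defined over a number field, which we may enlarge until it is dense in $F$.
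\end{proof}

\subsection{Orbital integrals}\hfill

A fibre of $f$ in $\Omega(F)$ is a finite union of open $G_0(F)$-orbits \cite[\S6.4]{PR}. For such an orbit $\cO$ put $I(\cO,\Phi)=\int_\cO\Phi\,|\theta|$. The integral converges, since $\theta$ is regular on a smooth closed subvariety of $V$ containing $\cO$. For $g\in G(F)$ we have $I(g\cO,g\Phi)=I(\cO,\Phi)$.

\begin{definition}
A function $\Phi\in\cS(V)$ is {\bf null} if $I(\cO,\Phi)=0$ for every $G_0(F)$-orbit $\cO\subset\Omega(F)$. The same definition applies to $V'$.
\end{definition}

Sections \ref{s2} and \ref{s3} are devoted to the next result.

\begin{theorem}\label{null}
Suppose that the space is defined over a number field dense in $F$. If $\Phi$ is null, then $\widehat\Phi$ is null.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{null}]
By Lemmas \ref{red1} and \ref{red2}, we need only prove $(\bf N)$ for such a space. Let $G^1$ be the inverse image of $T^1$ in $G(F)$. Its orbits in $\Omega(F)$ are the nonempty sets $\Omega_i\cap f^{-1}(tT^1)$. The hypothesis of $(\bf N)$ thus says that $\Phi\cdot(\omega\circ f)$ has integral zero over each $G^1$-orbit.

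Let $N\subset G(F)$ be the subgroup which preserves every $G_0(F)$-orbit in $\Omega(F)$. It has finite index in $\ker\chi$, because $G(F)/G_0(F)$ is abelian, $\nu$ is finite, and each fibre contains finitely many orbits. Let $K$ be a compact open subgroup which fixes $\Phi$ and on which $\omega\circ\chi=1$. Since $\chi(K)$ is open, $G^1/KN$ is finite. Summing over representatives of this group, put
$$\Phi_1=\sum_g\omega(\chi(g))^{-1}g\Phi .$$
The function
$$\cO\longmapsto\omega(f(\cO))\,I(\cO,\Phi_1)=\sum_g\omega(f(g^{-1}\cO))\,I(g^{-1}\cO,\Phi)$$
is $G^1$-invariant. By Fubini's theorem, its value at $\cO$ is a positive multiple of
$$\int_{G^1\cO}\Phi_1\,\omega(f)\,dx=[G^1:KN]\int_{G^1\cO}\Phi\,\omega(f)\,dx=0.$$
So $\Phi_1$ is null, and hence $\widehat\Phi_1$ is null. By \eqref{equiv},
$$[G^1:KN]\,Z'_j(\omega\xi\delta,\widehat\Phi)=Z'_j(\omega\xi\delta,\widehat\Phi_1)=0.\qedhere$$
\end{proof}

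\section{Mean values of theta series}\label{s2}

\subsection{Normalization of the measures}\hfill

In this section the space is defined over a number field $k$ with ad\`ele ring $\A$. Places are denoted by $u,v,w$, and $\go_u$, $q_u$ have their usual meaning. The letter $c$ stands for positive constants depending only on the fixed data.

Theorem \ref{null} involves $G$ only through $G_0$, $\Omega$ and $\Omega'$. We may therefore replace $G$ by $G_0T_1$, where $T_1\subset G$ is a $k$-torus mapping isogenously onto $T$. Then $G/G_0\to T$ is an isogeny, and the identity component $C_x$ of $G_x$ lies in $G_0$ for $x\in\Omega$. The group $C_x$ is unimodular, because $G_0$ is unimodular and preserves $\theta$. For $x\in\Omega(k)$, let $\rho(x)$ be the rank of the group of $k$-rational characters of $C_x$.

We give $G_0(\A)$ and $C_x(\A)$ their Tamagawa measures, and $Y_x=G_0(\A)/C_x(\A)$ the quotient measure. We use the formula
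\begin{equation}\label{tam}
\tau(C_x)\,|\ker^1(k,C_x)|=|\Pic(C_x)|.
\end{equation}
Here $\tau(C_x)$ is the volume of $C_x(\A)^1/C_x(k)$, and $\ker^1$ is the set of locally trivial classes in $H^1$. This is \cite[Th.~10.1]{San}, combined with the Hasse principle and Weil's conjecture for simply connected groups (Kneser, Harder, Chernousov, Kottwitz). The right side is bounded independently of $x$, since it is the order of the torsion in the Galois coinvariants of a fixed finitely generated group, the algebraic fundamental group.

Fix $x_0\in\Omega(k)$ and put $C=C_{x_0}$, $\Pi=G_{x_0}/C$ and $\widetilde\Omega=G/C$. Then $\widetilde\Omega\to\Omega$ is a torsor under the finite group $\Pi$. By Zariski--Nagata purity it extends to a $\Pi$-torsor over $V_P$. For $z\in V_P(\A)$ put
$$\hgt(z)=\prod_u\max\big(1,|z|_u,|P(z)|_u^{-1}\big).$$

\subsection{A counting estimate}\label{count}\hfill

Fix lattices in $V(k_u)$ at the finite places, almost all equal to $V(\go_u)$. For $R\ge2$, let $B_R\subset V(\A)$ be their product with the balls of radius $R$ at the infinite places. If $z\in B_R$ and $P(z)\in k^*$, the product formula gives
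\begin{equation}\label{htR}
\hgt(z)\le R^c.
\end{equation}

\begin{prop}\label{growth}
For $R\ge2$,
$$\sum_{x\in G_0(k)\backslash\Omega(k)}\tau(C_x)\,\vol\{g\in Y_x: gx\in B_R\}\le R^c .$$
\end{prop}

\begin{proof}
{\it (1) Grouping the terms.} Attach to $x$ the value $a=f(x)$ and the class $\sigma\in H^1(k,\Pi)$ of the fibre of $\widetilde\Omega$ over $x$. For a nonzero term, $a$ lies in a fixed lattice of $A$ and has size at most $R^c$. So at most $R^c$ values of $a$ occur.

Fix a finite set $S_0$ of places, containing the infinite ones, outside which the lattices are $V(\go_u)$ and all our data have good reduction, including the torsor over $V_P$. Let $S_a$ be the union of $S_0$ and the places where $P(x)$ is not a unit. The product of the $q_u$ over the finite places of $S_a$ is at most $R^c$.

For $u\notin S_a$, a nonzero term forces $x$ to be $G_0(k_u)$-conjugate to a point of $V_P(\go_u)$. Hence $\sigma$ is unramified at $u$. It is therefore split by a field of bounded degree and of discriminant at most $R^c$. There are at most $R^c$ such fields \cite{Sc}, and so at most $R^c$ classes $\sigma$.

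The point $x$ lifts to a rational point, with stabilizer $C_x$, of the twisted cover $\widetilde\Omega^\sigma$. The part of this cover above $f^{-1}(a)$ consists of at most $|\Pi|$ geometric $G_0$-orbits. It remains to bound by $R^c$ the contribution of the rational points of one such orbit $Y$.

{\it (2) Passage to local volumes.} The Galois module $X^*(C_y)$ is the same for all $y\in Y(k)$. Let $L=\prod L_u$ be its Artin $L$-function and $L^*$ the leading coefficient of $L$ at $1$. Up to a fixed constant, the measure on $G_0(\A)y$ is the restriction of the measure
$$m_Y=L^*\prod_uL_u(1)^{-1}|\theta|_u$$
on $Y(\A)$, where $L_u=1$ at infinity. The orbit $G_0(\A)y$ contains at most $|\ker^1(k,C_y)|$ rational orbits. By \eqref{tam}, the contribution of $Y$ is thus at most
$$c\,L^*\prod_uL_u(1)^{-1}m_u,$$
where $m_u$ is the $|\theta|_u$-volume of the part of $Y(k_u)$ above the $u$-component of $B_R$.

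By Artin's induction theorem, a fixed power of $L^*$ is a product, with bounded exponents, of residues of Dedekind zeta functions. The fields involved have bounded degree and discriminant at most $R^c$, so these residues lie between $R^{-c}$ and $R^c$. Hence $L^*\le R^c$.

{\it (3) The places outside $S_a$.} The variety $Y$ is a fibre of the twist by $\sigma$ of $G/C\to G/G_0$, over a point lying above $a$. This point is integral at $u$, because $(G/G_0)^\sigma\to T$ is finite. So $Y$ has a smooth model over $\go_u$, homogeneous under $G_0$ with connected stabilizers. Its integral points are the points above $\Omega(\go_u)$. By Lang's theorem and the order formula for connected groups over finite fields, their volume is $L_u(1)(1+O(q_u^{-2}))$.

The other points counted by $m_u$ lie above points which reduce into $V_P\setminus\Omega$. This set has codimension at least $2$ in the smooth fibre, so they contribute $O(q_u^{-2})$. Therefore $\prod_{u\notin S_a}L_u(1)^{-1}m_u\le c$.

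{\it (4) The places in $S_a$.} Since $V_P$ is affine, $\theta$ is the restriction to the fibres of a form $\sum_I\theta_I\,dx_I$ with $\theta_I\in k[V][1/P]$. By B\'ezout's theorem, a coordinate projection $x\mapsto x_I$ of $f^{-1}(a)$ has fibres of bounded cardinality on the set where it is \'etale. Hence
$$m_u\le c\,\max\big(1,R_u,|P(x)|_u^{-1}\big)^c,$$
where $R_u$ is the radius of the $u$-component of $B_R$. Also $L_u(1)^{-1}\le c$, and a constant raised to the power $|S_a|$ is at most $R^c$. So the product over $S_a$ is at most $R^c$.
\end{proof}

\subsection{A weight function}\hfill

Let $\xi_1,\dots,\xi_l$ be a basis of the group $X^*(C)$ of geometric characters. The variety $G/C$ is quasi-affine. By \cite{BHM}, every character of $C$ is then the character of an eigenvector in some $G$-module. We can thus choose a $G$-module $W$ over $k$ and eigenvectors $w_i^\pm\in W(\overline k)$ of $C$ with characters $\xi_i^{\pm1}$.

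Fix a basis of $W$ and use maximum norms. For a finite extension $K/k$, a nonzero $w\in W(K)$ and $g\in G_0(\A)$, let $\|gw\|$ be the product of the norms of $gw$ over the places of $K$, raised to the power $1/[K:k]$. It does not depend on $K$, and $\|w\|\ge1$. Define
$$\ell(g)=\sup_{w\in W(\overline k)\setminus\{0\}}\max\big(0,-\log\|gw\|\big).$$
This is a function on $G_0(\A)/G_0(k)$. Let $\|g\|$ be the product over $u$ of the larger of the operator norms of $g_u$ and $g_u^{-1}$. Then $\ell(1)=0$ and
\begin{equation}\label{lip}
|\ell(gh)-\ell(h)|\le\log\|g\|.
\end{equation}
For $x\in\Omega(k)$ and $0<\ep\le1$ put
$$M_{x,\ep}(g)=\int_{C_x(\A)/C_x(k)}e^{-\ep\ell(gh)}\,dh .$$

\begin{lemma}\label{weight}
{\rm (1)} We have $\ep^{\rho(x)}M_{x,\ep}(g)\le c\,\tau(C_x)\hgt(gx)^c$, uniformly in $x$, $g$ and $\ep$.

{\rm (2)} For each $x$, $\inf_\ep\ep^{\rho(x)}M_{x,\ep}(1)>0$.
\end{lemma}

\begin{proof}
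(1) Write $x=g_xx_0$ with $g_x\in G(\overline k)$. The vector $w_i^+\otimes w_i^-$ is fixed by $C$, so it defines a morphism $\widetilde\Omega\to W\otimes W$. Its coordinates are integral over $\overline k[\Omega]=\overline k[V][1/P]$. Evaluating at $gg_xC$, which lies above $gx$, we get
$$\|gg_xw_i^+\|\,\|gg_xw_i^-\|\le c\,\hgt(gx)^c .$$
For $h\in C_x(\A)$ put $t_i(h)=\log|\xi_i(g_x^{-1}hg_x)|$, with the idelic norm normalized as above. Then $\|ghg_xw_i^\pm\|=e^{\pm t_i(h)}\|gg_xw_i^\pm\|$. Consequently there are real numbers $b_i$, independent of $h$, such that
$$\ell(gh)\ge\max_i|t_i(h)-b_i|-\log\big(c\,\hgt(gx)^c\big).$$
The homomorphism $(t_i):C_x(\A)\to\R^l$ has kernel $C_x(\A)^1$, and its image is a subspace of dimension $\rho(x)$. It carries the measure on $C_x(\A)/C_x(k)$ to $\tau(C_x)$ times the Lebesgue measure defined by the lattice of rational characters. The subspace and this lattice depend only on the image of the Galois action on $X^*(C_x)\simeq X^*(C)$. That image lies in the finite group generated by $\Pi$ and the Galois action for $x_0$. So there are finitely many possibilities, and integration gives (1).

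(2) Let $S$ be the maximal split torus in the centre of a Levi subgroup of $C_x$. A subgroup $S^+\simeq\R^{\rho(x)}$ of its archimedean points is a complement of $C_x(\A)^1$. For $s\in S^+$ and $h$ in a fixed compact set, \eqref{lip} gives $\ell(sh)=O(1+|\log s|)$. Integrating over these elements gives (2).
\end{proof}

\subsection{The regularized Poisson formula}\hfill

All the above applies to $V'$, with base point $\varphi_Q(x_0)$ and the same function $\ell$. Fix an integer $\rho\ge0$. We call a Schwartz--Bruhat function $\Phi$ on $V(\A)$ {\it $\rho$-admissible} if $\Phi(gx)\ne0$, with $g\in G_0(\A)$ and $x\in V(k)$, implies $x\in\Omega(k)$ and $\rho(x)\le\rho$. We use the same term for $V'$. The adelic Fourier transform is taken with a character of $\A/k$ and the Tamagawa measure.

\begin{prop}\label{poisson}
There are constants $c_x\ge0$, indexed by the $G_0(k)$-orbits in $\Omega(k)\sqcup\Omega'(k)$ and positive when $\rho(x)=\rho$, with the following properties. The sums
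$$J(\Phi)=\sum_{x\in G_0(k)\backslash\Omega(k)}c_x\int_{Y_x}\Phi(gx)\,dg,\qquad
J'(\Psi)=\sum_{y\in G_0(k)\backslash\Omega'(k)}c_y\int_{Y_y}\Psi(gy)\,dg$$
converge absolutely for all Schwartz--Bruhat functions. If $\Phi$ and $\widehat\Phi$ are $\rho$-admissible, then $J(\Phi)=J'(\widehat\Phi)$.
\end{prop}

\begin{proof}
For every $N$, a Schwartz--Bruhat function is bounded by a multiple of $\sum_{j\ge1}2^{-jN}1_{B_{2^j}}$, for suitable lattices. Proposition \ref{growth} and \eqref{htR} therefore give, for any exponent $c$,
\begin{equation}\label{dom}
\sum_x\tau(C_x)\int_{Y_x}|\Phi(gx)|\hgt(gx)^c\,dg<\infty .
\end{equation}
Let $\iota_x$ be the index of $C_x(k)$ in the stabilizer of $x$ in $G_0(k)$. Put $c_x=0$ if $\rho(x)>\rho$. By Lemma \ref{weight} (1) and a diagonal argument, there is a sequence $\ep\to0$ along which $c_x=\lim\iota_x^{-1}\ep^\rho M_{x,\ep}(1)$ exists for all the other orbits, in both spaces. Lemma \ref{weight} (2) gives the positivity.

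By \eqref{lip}, $M_{x,\ep}(g)/M_{x,\ep}(1)\to1$ for each $g$. So $c_x\le c\,\tau(C_x)\hgt(gx)^c$ for all $g$, and \eqref{dom} gives the absolute convergence. Unfolding yields
$$\ep^\rho\int_{G_0(\A)/G_0(k)}e^{-\ep\ell(g)}\sum_{x\in V(k)}\Phi(gx)\,dg
=\sum_x\int_{Y_x}\Phi(gx)\,\iota_x^{-1}\ep^\rho M_{x,\ep}(g)\,dg$$
for $\rho$-admissible $\Phi$. By Lemma \ref{weight} (1), \eqref{dom} and dominated convergence, the right side tends to $J(\Phi)$. The same holds for $\widehat\Phi$ and $J'$. Since $\det_U=1$ on $G_0$, the Poisson formula in $U$ shows that the two left sides are equal.
\end{proof}

\section{The Fourier transform of a null function}\label{s3}

\subsection{Separation of the local orbits}\hfill

We use the following theorem of Kottwitz \cite[\S\S1--2]{Ko}. Let $H^\circ$ be a connected linear group over $k$, and $\pi_1$ the algebraic fundamental group of its reductive quotient. At a finite place, $H^1(k_u,H^\circ)$ is in natural bijection with the torsion of the local Galois coinvariants of $\pi_1$. The local invariants of a global class have sum zero in the global coinvariants.

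\begin{lemma}\label{isol}
Let $H$ be a linear algebraic group over $k$, not necessarily connected, and let $F$ be a nonarchimedean completion of $k$. There are a finite extension $k'\subset F$ of $k$, with corresponding place $v$, and a finite place $w\ne v$ of $k'$ such that:

{\rm (a)} every character of $H^\circ$ defined over $k'_w$ is defined over $k'$;

{\rm (b)} an $H$-torsor over $k'$ which has points at all places other than $v$ has a point at $v$.
\end{lemma}

\begin{proof}
Choose a finite Galois extension $K/k$ over which the Galois actions on $X^*(H^\circ)$ and $\pi_1$ are trivial and every geometric component of $H$ has a point. Let $v$ be the place defined by $F$. Replacing $k$ by a decomposition field, we may assume that $\Delta=\Gal(K/k)$ is the decomposition group at $v$. Put $n=|\Delta|$.

Call an extension of $k$ {\it large} if every component of $H$ defined over it has a rational point. By the theorems of Lang and Hensel, there is a finite set $S\ni v$ of places such that all finite extensions of $k_u$ are large for $u\notin S$.

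By weak approximation and Krasner's lemma, there is a field $k'$ of degree $2n$ over $k$ with
$$k'\otimes k_v\simeq k_v\times L,\qquad k'\otimes k_u\simeq(K\otimes k_u)^2\quad(u\in S\setminus\{v\}),$$
where $L$ is a field of degree $2n-1$ over $k_v$. Call $v$ and $w$ the places given by $k_v$ and $L$. All other completions of $k'$ are large. Since $2n-1$ is prime to $n$, the group $\Gal(Kk'/k')$ equals $\Delta$ and is the decomposition group at both $v$ and $w$. This proves (a).

Let $X$ be a torsor as in (b). Over $Kk'$, its set of components is a torsor under a constant finite group, and it is trivial at almost all places. By Chebotarev's theorem it is trivial. So the Galois group of $k'$ permutes the components of $X$ through $\Delta$.

Let $X^\circ$ be a component containing a $k'_w$-point. It is fixed by $\Delta$, so it is an $H^\circ$-torsor over $k'$, trivial at $w$. For $u\ne v,w$ we have $X\simeq H$ over the large field $k'_u$, so $X^\circ$ is trivial at $u$ too. Hence its invariant at $v$ vanishes in the global coinvariants of $\pi_1$. These coincide with the local coinvariants at $v$. Thus $X^\circ$ has a point at $v$.
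\end{proof}

\subsection{The auxiliary test function}\hfill

\begin{lemma}\label{packet}
Let $w$ be a finite place and $y_0\in\Omega'(k_w)$. There is a Schwartz--Bruhat function $\Phi_w$ on $V(k_w)$ such that:

{\rm (1)} the supports of $\Phi_w$ and $\widehat\Phi_w$ lie in the open orbits, and the stabilizers of their points are $G(k_w)$-conjugate to $G_{y_0}$;

{\rm (2)} on the fibre of $f'$ through $y_0$, the function $\widehat\Phi_w$ is the characteristic function of a neighbourhood of $y_0$ contained in $G_0(k_w)y_0$.
\end{lemma}

\begin{proof}
Let $l$ be the differential of $\log Q'$ at $y_0$. For $t\in k_w$ with $|t|$ large, define $\Phi_w$ by
$$\widehat\Phi_w(y)=\begin{cases}\psi_w\big(t\,l(y-y_0)\big)&\text{if }|y-y_0|\le|t|^{-2/3},\\ 0&\text{otherwise.}\end{cases}$$
On the fibre $Q'$ is constant, so $l(y-y_0)=O(|y-y_0|^2)$. The argument of $\psi_w$ is then $O(|t|^{-1/3})$. Since $G_0(k_w)y_0$ is open in the fibre, (2) follows.

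If $\Phi_w(x_E,x_U)\ne0$, then $(x_E,t^{-1}x_U)$ is within $O(|t|^{-1/3})$ of $\varphi_{Q'}(y_0)$. The latter point lies in $\Omega$ and has stabilizer $G_{y_0}$. The $G(k_w)$-orbits of $y_0$ and $\varphi_{Q'}(y_0)$ are open, and dilation of $U$ commutes with $G$. This gives (1).
\end{proof}

\subsection{Proof of Theorem \ref{null}}\hfill

Let $\Phi_v\in\cS(V)$ be null and suppose that $\widehat\Phi_v$ is not. The function $y\mapsto I(G_0(F)y,\widehat\Phi_v)$ is locally constant on $\Omega'(F)$, because $\widehat\Phi_v$ is fixed by an open subgroup of $G(F)$. So it takes a value $I_0\ne0$ at some $y_0\in\Omega'(k)$.

Apply Lemma \ref{isol} to the stabilizer $H$ of $y_0$ in $G_0$, and replace $k$ by $k'$. A change of $\psi$ only dilates $U^*$, so we may assume from the start that $\psi=\psi_{\Q_p}\circ\mathrm{tr}$ is the $v$-component of the standard global character. Put $\rho=\rho(y_0)$ and take $\Phi_w$ from Lemma \ref{packet}.

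Let $\Psi$ be any Schwartz--Bruhat function on $V'(\A^{v,w})$, and let $\Phi$ be the function with
$$\widehat\Phi=\widehat\Phi_v\otimes\widehat\Phi_w\otimes\Psi .$$
If the $G_0(\A)$-orbit of a rational point $x$ meets the support of $\Phi$ or of $\widehat\Phi$, then $x$ is generic and $C_x\simeq C_{y_0}$ over $k_w$. By Lemma \ref{isol} (a), $\rho(x)\le\rho$. So both functions are $\rho$-admissible.

In each term of $J(\Phi)$, the integral over $G_0(F)/C_x(F)$ is a multiple of $I(G_0(F)x,\Phi_v)=0$. Proposition \ref{poisson} now gives
\begin{equation}\label{zero}
J'(\widehat\Phi_v\otimes\widehat\Phi_w\otimes\Psi)=0 .
\end{equation}
By dominated convergence, \eqref{zero} remains true when $\Psi$ is the characteristic function of a compact set. We take the set $Ky_0$, where $K$ is a compact neighbourhood of $1$ in $G_0(\A^{v,w})$.

Suppose that $y$ contributes to \eqref{zero}. Then $y$ is $G_0(k_u)$-conjugate to $y_0$ for all $u\ne v,w$. In particular $f'(y)=f'(y_0)$. By Lemma \ref{packet} (2), $y$ is also conjugate to $y_0$ at $w$. Lemma \ref{isol} (b), applied to the torsor $\{g\in G_0:gy_0=y\}$, shows that the same holds at $v$.

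Every term of \eqref{zero} is therefore $I_0$ times a nonnegative number. For $y=y_0$ this number is positive, since $c_{y_0}>0$. This contradiction proves Theorem \ref{null}, and with it Theorem \ref{main}.\qed

\section{The case of a single open orbit}\label{s4}

\subsection{The explicit formulas}\hfill

From now on $E=0$, $n=\dim V$, and we add a third hypothesis.

\begin{itemize}
\item[$(\bf H_3)$] {\it The space is defined over $\Q$, the group $G$ is split reductive, and $G(F)$ is transitive on $\Omega(F)$ for every $p$-adic field $F$.}
\end{itemize}

We recall some facts on regular reductive spaces \cite[Chap.~2]{Ki2}. One has $\Omega=V_P$, and the stabilizer $H$ of a point of $\Omega(\Q)$ is reductive. As $G$ is split, $T=\mathbb G_m^r$, and $f'=(1/f_i^*)$ where $f_i^*\in\Q[V^*]$ has the same degree as $f_i$. Writing $e_i$ for the standard basis of $\Z^r$, we have
$$f_i^*(\partial)f^{s+e_i}=b_i(s)f^s,\qquad\deg b_i=\deg f_i .$$
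We use dual bases of $V$ and $V^*$, and self-dual measures in the functional equation. The matrix of Theorem \ref{main} is now a scalar $\gamma(\omega)$. We write $\gamma(s,\eta,\psi)$ for Tate's factor, and we view $\lambda\in\Z^r$ as a cocharacter of $T$.

\begin{theorem}\label{explicit}
Let $m=\rank G-\rank H$. There are integers $a_1,\dots,a_m\ge1$, vectors $\lambda_1,\dots,\lambda_m$ in $\N^r\setminus\{0\}$, and a normalization of the $f_i^*$ over $\Q$, with the following properties.

{\rm (1)} If $p$ is large and $V(\go)$ has volume $1$, then
$$\int_{V(\go)}\prod_i|f_i(x)|^{s_i}\,dx=\prod_{j=1}^m\frac{1-q^{-a_j}}{1-q^{-a_j-\langle\lambda_j,s\rangle}} .$$

{\rm (2)} For every $p$-adic field $F$ there is a constant $\ep_F\ne0$, equal to $1$ if $p$ is large, such that for all $\omega$ and $\psi$
$$\gamma(\omega)=\ep_F\prod_{j=1}^m\gamma(a_j,\omega\circ\lambda_j,\psi).$$

{\rm (3)} For $1\le i\le r$,
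$$b_i(s)=\prod_{j=1}^m\ \prod_{0\le l<\langle\lambda_j,e_i\rangle}\big(\langle\lambda_j,s\rangle+a_j+l\big).$$
\end{theorem}

\begin{lemma}
Without changing $\Omega$ or $m$, we may assume that $G_0$ and $H$ are connected, semisimple and simply connected.
\end{lemma}

\begin{proof}
After a central extension of $G$ by a split torus, $G_0$ is simply connected. By Hilbert's Theorem 90 the orbits are unchanged. Now $H^1(F,G)=1$ by Kneser's theorem, so $(\bf H_3)$ gives $H^1(F,H)=1$ for all $F$.

Some finite subgroup of $H$ meets every component, and it is constant over a suitable $F$. If $H$ were disconnected, an unramified homomorphism into this subgroup would give a nontrivial class. So $H$ is connected. By Kottwitz's theorem $\pi_1(H)$ has no torsion, that is, $[H,H]$ is simply connected.

Since $\Pic(\Omega)=0$ geometrically, the restriction $X^*(G)\to X^*(H)$ is onto. A section of it defines a homomorphism $G\to H/[H,H]$ extending the projection of $H$. Its kernel contains $G_0$ and is transitive on $\Omega$ with stabilizer $[H,H]$. This kernel is therefore connected and split reductive, and we replace $G$ by it.
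\end{proof}

We now have $G/G_0=T$, so $\det_V=\chi^\kappa$ for some $\kappa\in\Z^r$.

\subsection{Bundles on an elliptic curve}\hfill

Fix an embedded resolution of $\{P=0\}$ over $\Q$, with numerical data $N_i\in\N^r\setminus\{0\}$ and $\nu_i\ge1$, and with strata $D_I^\circ$. Let $p$ be so large that this resolution and all our data have good reduction, and let $q=p^e$. Denef's formula \cite{D2} reads
\begin{equation}\label{denef}
Z_q(t):=\int_{V(\go)}t^{\operatorname{ord}f(x)}dx
=q^{-n}\sum_I|D_I^\circ(\F_q)|\prod_{i\in I}\frac{(q-1)q^{-\nu_i}t^{N_i}}{1-q^{-\nu_i}t^{N_i}} .
\end{equation}
It is proved by a change of variables on each residue disc, and holds for local fields of either characteristic with residue field $\F_q$. Put $Z^\sharp_q=q^{\dim G}Z_q/|G(\F_q)|$. By Lang's theorem, $Z_q^\sharp(0)=q^{\dim H}/|H(\F_q)|$.

Let $\cC$ be an elliptic curve over $\F_p$ with origin $\infty$. Consider the pairs $(\cE,x)$, where $\cE$ is a $G$-bundle on $\cC_{\F_q}$ and $x$ is a section of the vector bundle $V_\cE$ whose value at $\infty$ lies in the open orbit. For $d\in\N^r$, let $N_d(q)$ be the number of pairs for which the divisor of $f(x)$ has degree $d$. Here and below, objects are counted with weight $1/|\mathrm{Aut}|$.

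\begin{lemma}\label{euler}
With $u$ running over the closed points of $\cC_{\F_q}$,
$$\sum_dN_d(q)\,q^{-\langle\kappa,d\rangle}t^d=Z^\sharp_q(0)\prod_{u\ne\infty}Z^\sharp_{q_u}(t^{\deg u}).$$
\end{lemma}

\begin{proof}
Let $K$ be the function field and $\A$ its ad\`ele ring. The sets $H^1(K,G)$, $H^1(K,H)$ and $H^1(K_u,H)$ are trivial, by the theorems of Harder \cite{Ha} and Bruhat--Tits. So $G$-bundles correspond to adelic double cosets, and $G$ is transitive on the points of $\Omega$ over $K$, $K_u$ and $\go_u$.

Let $\Phi$ be the characteristic function of $\Omega(\go_\infty)\times\prod_{u\ne\infty}V(\go_u)$. Give $\prod G(\go_u)$ and $\prod H(\go_u)$ volume $1$. Then $N_d(q)$ is the integral of $\sum_{x\in\Omega(K)}\Phi(gx)$ over the part of degree $d$ of $G(\A)/G(K)$.

After unfolding, this is $\vol(H(\A)/H(K))$ times the integral of $\Phi$ over the part of degree $d$ of $\Omega(\A)$. The local invariant measures are $|f|^{-\kappa}dx/Z_{q_u}(0)$. Since $\tau(H)=1$ \cite{GL} and the genus is $1$, the volume equals $\prod_uZ^\sharp_{q_u}(0)$. The formula follows.
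\end{proof}

\begin{lemma}\label{finite}
There are finitely many stacks $\mathcal Y_i$, of finite type over $\F_p$ and with affine stabilizers, and series $R_{i,d}\in\Z((q^{-1}))$ convergent for large $q$, such that
$$N_d(q)=\sum_i|\mathcal Y_i(\F_q)|\,R_{i,d}(q)$$
for each $d$ and all large $q=p^e$. The stacks do not depend on $d$.
\end{lemma}

\begin{proof}
Every $G$-bundle has a unique canonical reduction to a standard parabolic subgroup $LN$ \cite{Be}. The associated $L$-bundle $\cE_L$ is semistable, and its degree $\eta\in\pi_1(L)$ is positive on the roots of $N$. The semistable $L$-bundles of degree $\eta$ form a stack of finite type \cite{HN}.

Let $S$ be the connected centre of $L$. On an elliptic curve, semistable bundles are strongly semistable \cite{Su}. So, by \cite{RR}, a representation of $L$ on which $S$ acts by a character $\mu$ gives a semistable vector bundle, of slope $\langle\mu,\eta\rangle$. In positive slope such a bundle has $H^1=0$ and $h^0=\deg$. It follows that $\cE$ is induced from $\cE_L$, and that $|\mathrm{Aut}\,\cE|=q^{a}|\mathrm{Aut}\,\cE_L|$ with $a$ depending only on $(L,\eta)$.

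Write $V=V_-\oplus V_0\oplus V_+$, grouping the weights of $S$ according as their slope is negative, in $[0,1]$, or greater than $1$. The bundle $V_{-,\cE}$ has no sections. The sections of $V_{+,\cE}$ map onto the fibre at $\infty$, with a kernel whose dimension depends only on $(L,\eta)$.

Let $\mathcal Y_{L,\eta}$ be the stack of triples $(\cE_L,x_0,z)$. Here $\cE_L$ is semistable of degree $\eta$, $x_0$ is a section of $V_{0,\cE}$, $z$ lies in the fibre of $V_{+,\cE}$ at $\infty$, and $x_0(\infty)+z$ lies in the open orbit. The contribution of $(L,\eta)$ is $q^{b}|\mathcal Y_{L,\eta}(\F_q)|$, with $b$ depending only on $(L,\eta)$.

There are finitely many possibilities for $L$, the decomposition of $V$, the slopes on $V_0$, and the class of $\eta$ modulo $X_*(S)$. Two degrees with the same data differ by a cocharacter of $S$ which acts trivially on $V_0$. Twist $\cE_L$ by the image under this cocharacter of the line bundle $\cO_\cC(\infty)$, trivialized at $\infty$. This identifies the two stacks, so only finitely many stacks occur.

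We discard the empty ones, and let $R_{i,d}$ be the sum of the powers $q^b$ attached to $\mathcal Y_i$ in degree $d$. By Lemma \ref{euler}, $N_d(q)$ is finite. So $R_{i,d}$ converges at any $q$ for which $\mathcal Y_i(\F_q)$ is nonempty. It is therefore a Laurent series in $q^{-1}$ which converges for all larger $q$.
\end{proof}

\subsection{The Igusa zeta function}\hfill

We prove Theorem \ref{explicit} (1). We write $Z_q$ as an infinite product, and show that Lemma \ref{finite} forces the product to be finite, with all exponents of one sign.

{\it (1) A formal product.} By Steinberg's formula,
$$|G(\F_q)|=q^{\dim G}\prod_i(1-q^{-d_i}),\qquad|H(\F_q)|=q^{\dim H}\prod_i(1-\zeta_i^eq^{-d'_i}).$$
Here the $d_i$ and $d'_i\ge2$ are the degrees of the two groups, and the $\zeta_i$ are roots of unity. Let $\mathcal W\subset\C^*$ be the group generated by $p$, the $\zeta_i$, and the Frobenius eigenvalues on the compactly supported cohomology of the $D_I^\circ$. Its rank is bounded independently of $p$. For $a\in\mathcal W$, the number $\mathrm w(a)=-2\log_p|a|$ is an integer, by Deligne's theorem.

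By \eqref{denef}, there is a series $\mathbf Z\in\Z[\mathcal W][[t]]$ which specializes to $Z_q$ under $[a]\mapsto a^e$. It involves only elements with $\mathrm w(a)\ge0$. In the completion for the gradings by $\mathrm w$ and $d$, there is a unique factorization
\begin{equation}\label{prod}
\mathbf Z^\sharp:=\frac{\mathbf Z}{\prod_i(1-[p^{-d_i}])}=\prod_{a,d}\big(1-[a]t^d\big)^{-M(a,d)},\qquad M(a,d)\in\Z,
\end{equation}
with finitely many factors in each bidegree. The factors with $d=0$ are the $(1-[\zeta_ip^{-d'_i}])^{-1}$. Taking logarithms shows that, for fixed $d$, the series $\sum_aM(a,d)[a]$ is a quotient of an element of $\Q[\mathcal W]$ by finitely many factors $1-[p^{-j}]$. So all the specializations below converge absolutely, coefficient by coefficient in $t$.

{\it (2) Choice of the curve.} By Deuring's theorem, every integer strictly between $0$ and $2\sqrt p$ is the trace of the Frobenius $\alpha$ of an ordinary elliptic curve over $\F_p$. An imaginary quadratic field has at most $12$ integers of norm $p$. So the number of fields $\Q(\alpha)$ tends to infinity with $p$.

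The elements $\alpha/\overline\alpha=\alpha^2/p$ coming from distinct fields are multiplicatively independent. Indeed, they are nonzero Galois eigenvectors in $\overline\Q^*\otimes\Q$ with distinct characters. For large $p$ we can thus choose $\cC$ so that no nonzero power of $\alpha$ lies in $\mathcal W$.

{\it (3) The powers of $\alpha$ are bounded.} The zeta function of $\cC\setminus\{\infty\}$ over $\F_q$ is $(1-\alpha^eX)(1-\overline\alpha^eX)/(1-qX)$. Hence the series of Lemma \ref{euler} is the specialization of
$$\mathbf N=\mathbf Z^\sharp(0)\prod_{a,d}\left(\frac{(1-[\alpha a]t^d)(1-[\overline\alpha a]t^d)}{1-[pa]t^d}\right)^{M(a,d)} .$$
A stack of finite type with affine stabilizers is stratified by quotients $[X/GL_N]$ \cite{Kr}. So Lemma \ref{finite} expands each $N_d(q)$ as a sum $\sum c_bb^e$, in which $b$ runs over finitely many cosets of $p^\Z$ that do not depend on $d$. Such an expansion, valid for all large $e$, is unique: compare the terms of largest modulus. Therefore the elements $\alpha^ja$, with $a\in\mathcal W$, which occur in $\mathbf N$ have $|j|$ bounded.

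{\it (4) The product is finite.} Choose algebraically independent $\vartheta_1,\dots,\vartheta_r\in\C$. With new variables $y$ and $z$, substitute
$$[\alpha^ja]\mapsto\alpha^ja\,z^jy^{\mathrm w(a)-j},\qquad t_i\mapsto\vartheta_iy^3 .$$
The monomials $[a]t^d$ of \eqref{prod} become distinct elements $x\in y^3\C[[y]]$, with finitely many of each order. Write $M_x$ for their exponents. The factors of $\mathbf N$ which do not involve $z$ become a unit of $\C[[y]]$. So step (3) shows that
$$\Theta(z)=\prod_x\Big(\big(1-\alpha zx/y\big)\big(1-\overline\alpha x/(zy)\big)\Big)^{M_x}$$
is a Laurent polynomial in $z$ over $\C((y))$.

Write $\Theta=\Theta_+/\Theta_-$ according to the sign of $M_x$. The products $\Theta_\pm$ converge for every nonzero $z\in\C((y))$, and $\Theta_+=\Theta\,\Theta_-$. The zeros $y/(\alpha x)$ and $\overline\alpha x/y$ of the factors are pairwise distinct. A zero of $\Theta_-$ would be a zero of $\Theta_+$, so all $M_x\ge0$. As $\Theta$ has finitely many zeros, almost all $M_x$ vanish. We conclude that, for all $e$,
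$$Z_q(t)=Z_q(0)\prod_j(1-\beta_j^et^{\lambda_j})^{-1},$$
with finitely many $\beta_j\in\mathcal W$ and $\lambda_j\in\N^r\setminus\{0\}$.

{\it (5) The numbers $\beta_j$.} The series $Z_q$ converges on the closed unit polydisc, so $|\beta_j|<1$. The relation $Z_q(1,\dots,1)=1$ gives, for all $e$,
$$\prod_j(1-\beta_j^e)\prod_i(1-\zeta_i^ep^{-ed'_i})=\prod_i(1-p^{-ed_i}).$$
Take logarithms and cancel the terms of largest modulus in turn. We find that the $\beta_j$ and the $\zeta_ip^{-d'_i}$ together form the family of the $p^{-d_i}$. Thus there are $m$ numbers $\beta_j$, and $\beta_j=p^{-a_j}$, where the $a_j$ are the degrees of $G$ with those of $H$ removed. In particular
\begin{equation}\label{dim}
\sum_j(2a_j-1)=\dim G-\dim H=n.
\end{equation}
Finally, the image of $\mathbf Z$ under $[a]\mapsto y^{\mathrm w(a)}$ determines the pairs $(a_j,\lambda_j)$. This image depends only on the virtual Poincar\'e polynomials of the $D_I^\circ$, which are the same for all large $p$. This proves (1).\qed

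\subsection{The gamma factor and the $b$-function}\label{gamma}\hfill

We prove parts (2) and (3) of Theorem \ref{explicit}. Part (1) also applies to $V^*$. It gives pairs $(a_j,\lambda'_j)$ with the same $a_j$, since $H$ is the same. Locally and globally, put
$$L=\prod_jL(a_j,\omega\circ\lambda_j),\qquad L^\vee=\prod_jL(1-a_j,\omega^{-1}\circ\lambda_j),\qquad L'=\prod_jL(a_j,(\omega\delta)^{-1}\circ\lambda'_j).$$
Let $\gamma^0(\omega)$ be the product of Tate factors in (2), and put $\ep=\gamma/\gamma^0$. If $p$ is large and $\omega$, $\psi$ are unramified, part (1) gives $\gamma=L'/L$, and so $\ep=L'/L^\vee$.

{\it (1) A product formula.} Let $k$ be a totally imaginary number field of degree $2N\ge4$, with its standard additive character. Let $\omega$ be a character of $T(\A)/T(k)$. Take a factorizable $\Phi$ whose component at one complex place is $(f_1^*\cdots f_r^*)(\partial)\phi$, with $\phi\in C_c^\infty(\Omega(\C))$. We choose $\phi$ so that the zeta integral of this component is not identically zero on the twists of $\omega$. Both $\Phi$ and $\widehat\Phi$ vanish on the adelic orbits of singular rational points. By the Poisson formula,
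$$\int_{G(\A)/G(k)}(\omega\delta)(\chi(g))\sum_{x\in\Omega(k)}\Phi(gx)\,dg
=\int_{G(\A)/G(k)}\omega(\chi(g))\sum_{y\in\Omega'(k)}\widehat\Phi(gy)\,dg,$$
the two integrands being equal.

The sets $H^1(k,H)$ and $H^1(k_u,H)$ are trivial \cite[Chap.~6]{PR}. So both sides unfold to Euler products, whose unramified factors are those of $L$ and $L'$ respectively. The first converges absolutely for $\operatorname{Re}\omega\gg0$ and the second for $\operatorname{Re}\omega\ll0$. By convexity the integral converges for all $\omega$ and is entire. For a large finite set $S$ of places, we obtain an identity of meromorphic functions
$$L^S\prod_{u\in S}Z(\omega_u,\Phi_u)=c_k\,L'^S\prod_{u\in S}Z'(\omega_u\delta,\widehat\Phi_u),$$
where $c_k>0$ does not depend on $\omega$, $\Phi$ or $S$.

Varying $\Phi$ at a second complex place shows that the local functional equation holds over $\C$ as well. Dividing by Tate's equation $L^S=L^{\vee S}\prod_{u\in S}\gamma^0_u$, we get
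\begin{equation}\label{pf}
\prod_u\ep_u(\omega_u)=c_k^{-1}\qquad(\operatorname{Re}\omega\ll0).
\end{equation}

{\it (2) The complex places.} Write $\psi_\C(z)=e^{c(z+\overline z)}$ and $\omega(t)=t^s\overline t^{\,s'}$. Applying the functional equation to $f_i^*(\partial)\Phi$ gives
$$\gamma_\C(\omega t_i)=c^{\deg f_i}\,b_i(s)^{-1}\gamma_\C(\omega).$$
Let $b_i^0$ be the product in Theorem \ref{explicit} (3). The same computation in dimension one gives
$$\gamma_\C^0(\omega t_i)=c^{\deg b_i^0}\,b_i^0(s)^{-1}\gamma_\C^0(\omega).$$
There are similar formulas for $\overline t_i$, with $s'$ in place of $s$.

Take $\omega=|\cdot|^s$ in \eqref{pf}, and let $D(s)$ be the product over the finite places. Then $D\,\ep_\C^N$ is constant. Restrict to a line $s=s_0+z\mu$, with $\mu\in\Z_{>0}^r$ and $s_0$ generic. Each $\ep_u$ is then a rational function of $q_u^z$, and almost all are equal to $L'_u/L_u^\vee$. So $D$ is an exponential times a Dirichlet series, and as $z\to-\infty$
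\begin{equation}\label{asym}
D(s_0+z\mu)=c(s_0)\,e^{Bz}\big(1+O(2^z)\big).
\end{equation}
Here $c(s_0)\ne0$, and the real number $B$ does not depend on the generic point $s_0$.

The quotient $D(s)/D(s+e_i)$ is a constant multiple of $(b_i^0/b_i)^{2N}$. By \eqref{asym}, this rational function tends to a constant exponentially fast on each of our lines. It is therefore constant on each line, and hence constant. We rescale $f_i^*$ by a rational number so that $b_i=b_i^0$. This proves (3), and comparing degrees gives
\begin{equation}\label{deg}
\sum_j\lambda_j=(\deg f_1,\dots,\deg f_r).
\end{equation}

With this normalization, $\ep_\C$ is invariant under twisting by $t_i$ and $\overline t_i$. So $D$ is $\Z^r$-periodic, and \eqref{asym} forces it to be constant. Every character of $T(\C)$ is such a twist of some $|\cdot|^s$. Hence $\ep_\C$ is constant.

{\it (3) The finite places.} Since $D$ is constant, uniqueness of Dirichlet expansions shows that $L'_u=L_u^\vee$ at the large primes which split completely in $k$. This is an identity of rational functions in $q$ and $q^s$, so it holds for all $q$. Thus $\ep=1$ whenever $p$ is large and $\omega$, $\psi$ are unramified.

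Now let $F$ be arbitrary, and choose $k$ as above with $F$ as a completion. Let $S$ be a large finite set of finite places, containing the place of $F$. By \eqref{pf}, the product $\prod_{u\in S}\ep_u(\omega_u)$ is constant on the Hecke characters which are unramified at the other finite places.

The group $\prod_{u\in S}T(k_u)$ injects into $T(\A)/T(k)\prod_{u\notin S}T(\go_u)$, the last product being over finite places. By duality, the restrictions of these Hecke characters are dense in its unitary dual. So $\prod_{u\in S}\ep_u(\omega_u)$ is constant when the $\omega_u$ vary independently. Each $\ep_u$ is therefore constant.

It remains to vary $\psi$. The Hessian of $\log Q$ is a multiple of $f^{-2\kappa}$, so $\sum_i\kappa_i\deg f_i=n$. Replacing $\psi(x)$ by $\psi(ax)$ thus multiplies $\gamma$ by $\omega(a^{\deg f_1},\dots,a^{\deg f_r})|a|^{n/2}$. By \eqref{dim} and \eqref{deg}, it multiplies $\gamma^0$ by the same factor. So $\ep_F$ does not depend on $\psi$, and for large $p$ the unramified case gives $\ep_F=1$.\qed

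\begin{cor}
Assume $(\bf H_1)$, $(\bf H_2)$ and $(\bf H_3)$, and let $h$ be a nonconstant relatively invariant polynomial over $\Q$. For large $p$, the real part of a pole of order $l$ of $\int_{V(\go)}|h|^sdx$ is a root of multiplicity at least $l$ of the Bernstein--Sato polynomial of $h$.
\end{cor}

\begin{proof}
We may assume that $h=f^\mu$ with $\mu\in\N^r$. By \cite[Cor.~2.5.10]{Gy}, the Bernstein--Sato polynomial is proportional to the polynomial $b$ defined by $f^{*\mu}(\partial)h^{s+1}=b(s)h^s$. Iterating Theorem \ref{explicit} (3) gives
$$b(s)=\prod_j\ \prod_{0\le i<\langle\lambda_j,\mu\rangle}\big(\langle\lambda_j,\mu\rangle s+a_j+i\big).$$
By Theorem \ref{explicit} (1), the factors with $i=0$ account for all the poles.
\end{proof}

\end{document}
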